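\documentclass[reqno, 11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs, amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\eps{\varepsilon}
\def\Hm{{\mathscr H}_\phi}
\def\F{{\mathscr F}}
\def\G{{\mathscr G}}
\def\x{{\mathbf x}}
\def\t{{\mathsf t}}
\def\h{{\mathsf h}}

\begin{document}

\title[Hausdorff measure of the range in the critical dimension]
{The Hausdorff measure of the range of Gaussian random fields with sectorial local nondeterminism in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $r^d\log(1/r)\log\log\log(1/r)$ is the exact Hausdorff measure function for the range of a Gaussian random field with sectorial local nondeterminism in the critical dimension. No stationarity, Markov property or harmonizable representation is assumed. Under further conditions on the covariance, we compute the Hausdorff measure of the image of every Borel set, including the constant. The results apply to fractional Brownian motion, the Brownian sheet, fractional Brownian sheets with arbitrary Hurst indices, and systems of linear stochastic wave equations.
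\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a compact interval in $\R^N$, and let $v=\{v(x):x\in T\}$ be a continuous centered Gaussian random field in $\R^d$ whose components $v_1,\dots,v_d$ are independent and identically distributed. Suppose for the moment that its increments have order $|x-y|^\alpha$. When $N<\alpha d$, the range $v(T)$ has dimension $N/\alpha$, and when $N>\alpha d$, it has positive Lebesgue measure \cite{P78}. This paper determines its size in the critical case $N=\alpha d$.

For $N<\alpha d$, the exact Hausdorff measure function of the range of fractional Brownian motion is $r^{N/\alpha}\log\log(1/r)$, by work of Goldman \cite{G88} and Talagrand \cite{T95}. Extensions to fields with stationary increments and strong local nondeterminism (LND) are due to Xiao \cite{X96} and Luan and Xiao \cite{LX12}. The Brownian sheet, treated by Ehm \cite{E81}, has only the weaker property of sectorial LND \cite{KX07}. For a class of fields modelled on the sheet, Lee \cite[Theorem 1.4]{Lee} proved that the measure function is $r^{N/\alpha}(\log\log(1/r))^N$, and he left the case $N=\alpha d$ as an open problem.

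The classical critical example is planar Brownian motion. Ray \cite{R63} and Taylor \cite{T64} showed that its measure function is the case $d=2$ of
\[ \phi(r)=r^d\log(1/r)\log\log\log(1/r). \]
Talagrand \cite{T98} proved that the range of a critical fractional Brownian motion has $\sigma$-finite $\phi$-measure. Recently, Hakiki, Lee and Xiao \cite[Theorem 1.5]{HLX} proved finiteness for approximately isotropic fields with stationary increments and strong LND; they also allow logarithmic factors in the variance, which we do not consider. These last two results are upper bounds. To our knowledge, the matching lower bound was not known for fractional Brownian motion other than planar Brownian motion, and the measure function was not known for the critical Brownian sheet with $N\ge2$.

We allow different regularity in different directions. Fix $H_1,\dots,H_N\in(0,1)$, and write
\[ [z]=\Big(\sum_{i=1}^N|z_i|^{2H_i}\Big)^{1/2},\qquad \rho(x,y)=[x-y],\qquad \sigma(x,y)={\|v_1(x)-v_1(y)\|}_{L^2}. \]
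Throughout the paper we are in the \emph{critical dimension}
\begin{equation}\label{crit}
d=\sum_{i=1}^N\frac1{H_i}.
\end{equation}
When all $H_i$ equal $\alpha$, this reads $N=\alpha d$, and the next assumption is Assumption 1.1 of \cite{Lee}; see also \cite{X}.

\begin{assumption}\label{a1}
There are constants $c_0,c_1\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] $c_0^{-1}\rho(x,y)\le\sigma(x,y)\le c_0\rho(x,y)$ for $x,y\in T$.
\item[(b)] (Sectorial LND) For $n\ge1$ and $x,y^1,\dots,y^n\in T$, with $y^0=0$,
\[ \mathrm{Var}(v_1(x)\,|\,v_1(y^1),\dots,v_1(y^n))\ge c_1\sum_{i=1}^N\min_{0\le k\le n}|x_i-y^k_i|^{2H_i}. \]
\end{enumerate}
\end{assumption}

The second assumption is needed only to identify the measure. It says that increments of very different sizes at a common point are nearly uncorrelated. It follows from Assumption 1.2 of \cite{Lee} when the constants there are uniform in the base point (Lemma \ref{lem:lee}).

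\begin{assumption}\label{a2}
There are constants $c_2,\gamma>0$ such that, for $s,x,y\in T$ with $0<\rho(y,s)\le\rho(x,s)$,
\[ \frac{|\E[(v_1(x)-v_1(s))(v_1(y)-v_1(s))]|}{\rho(x,s)\rho(y,s)}\le c_2\bigg[\Big(\frac{\rho(y,s)}{\rho(x,s)}\Big)^\gamma+\rho(x,s)^\gamma\bigg]. \]
\end{assumption}

We write $\lambda$ for Lebesgue measure on $\R^N$ and $\Hm$ for the $\phi$-Hausdorff measure. Our main results are the following two theorems.

\begin{theorem}\label{thm1}
Assume \eqref{crit} and Assumption \ref{a1}. There are constants $C_1,C_2\in(0,\infty)$ with the following properties. Almost surely, there is an integrable function $\theta\ge C_1$ on $T$ such that
\[ \Hm(v(A))=\int_A\theta(s)\,ds\quad\text{for all Borel sets }A\subset T. \]
Moreover, ${\|\Hm(v(J))\|}_{L^2}\le C_2\lambda(J)$ for every interval $J\subset T$. In particular, a.s., $0<\Hm(v(A))<\infty$ for all Borel sets $A\subset T$ with $\lambda(A)>0$.
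\end{theorem}

For $N<\alpha d$, Assumption \ref{a1} does not determine the measure function: fractional Brownian motion and the fractional Brownian sheet both satisfy it, and their powers of $\log\log(1/r)$ are $1$ and $N$. Theorem \ref{thm1} shows that this distinction disappears in the critical dimension. Under Assumption \ref{a1} alone, $\theta$ need not have a deterministic upper bound (Section \ref{ex:random}).

\begin{theorem}\label{thm2}
Assume \eqref{crit} and Assumptions \ref{a1} and \ref{a2}.
\begin{enumerate}
\item[(a)] There is a finite constant $C_3$ such that, a.s.,
\[ C_1\lambda(A)\le\Hm(v(A))\le C_3\lambda(A)\quad\text{for all Borel sets }A\subset T. \]
\item[(b)] Suppose also that $u^{-d}\lambda\{x\in T:\sigma(x,s)\le u\}$ converges, as $u\to0$, to a continuous function $V(s)$, locally uniformly in the interior of $T$. Then, a.s.,
\begin{equation}\label{formula}
\Hm(v(A))=2^{3d/2}\,\Gamma(d/2)\int_A\frac{ds}{V(s)}\quad\text{for all Borel sets }A\subset T.
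\end{equation}
\end{enumerate}
\end{theorem}

For example, the $N$-parameter Brownian sheet in $\R^{2N}$ satisfies
\[ \Hm(v([0,1]^N))=\frac{4^N\,N!\,(N-1)!}{N^N}\quad\text{a.s.} \]

Two ideas come from Talagrand \cite{T98} (see also \cite{HLX}): covering the range in successive stages by balls with large sojourn time, and bounding moments from below by a binary arrangement of points. The crude moment bound behind Lemma \ref{lem:M} is the one used in \cite[Proposition 4.1]{Lee}. It produces a factor $(n!)^N$, and we show that in the critical dimension the true factor is $n!$. A related phenomenon is known for intersections of random walks in $\mathbb Z^4$ \cite{MR97}. The main additional difficulty is that Assumption \ref{a1} provides no independence between scales. We therefore condition on the values of $v$ on a grid, and show that the resulting drift, which may be as rough as $v$ itself, costs only a power of its roughness.

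Section 2 fixes notation and collects standard facts. Section 3 contains the sojourn time estimates. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5, and Section 6 gives the examples. The letters $c,C$ denote positive finite constants, which may change from line to line and depend only on the constants in the assumptions in force.

\section{Preliminaries}

As in \cite{Lee}, $\Hm(F)$ is the limit as $\delta\to0$ of the infimum of $\sum_k\phi(2r_k)$ over covers of $F$ by closed balls of radii $r_k\le\delta$. Theorems \ref{thm1} and \ref{thm2} remain true, with the same constants, if arbitrary covering sets are allowed; one uses the isodiametric inequality in \eqref{mass} below. We write $\omega_d$ for the volume of the unit ball of $\R^d$.

We use two covering theorems \cite[Theorems 2.1 and 2.8]{M}. First, a family of closed balls with bounded radii has a disjoint subfamily whose fivefold enlargements cover its union. Second, if $m$ is a Radon measure and a family contains arbitrarily small closed balls centered at each point of a set $F$, then a disjoint subfamily covers $m$-almost all of $F$.

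The \emph{level} of $z\in\R^N\setminus\{0\}$ is $\Lambda(z)=\log(1/[z])$. By scaling and \eqref{crit}, $\lambda\{[z]\le u\}=cu^d$. Hence the image of $[z]^{-d}dz$ under $\Lambda$ is a multiple of Lebesgue measure.

For real $j\ge1$, let $a_i(j)$ be the largest power of $2$ with $a_i(j)^{H_i}\le e^{-j}$. A \emph{cell of level $j$} is an interval $\prod_i[k_ia_i(j),(k_i+1)a_i(j)]$ with $k_i\in\mathbb Z$. Cells are nested. Those of level $j$ have $\rho$-diameter at most $\sqrt Ne^{-j}$ and volume comparable to $e^{-jd}$. We write $I^*$ for the interval concentric with $I$ whose sides are half as long.

\begin{lemma}\label{lem:mc}
Let $\Omega_j$ be the event that $v$ oscillates by at most $je^{-j}$ on $I\cap T$ for every cell $I$ of level $j$. Then $\P(\Omega_j^c)\le e^{-j}$ for large $j$.
\end{lemma}

\begin{proof}
By Dudley's bound and Gaussian concentration \cite{LT}, a given cell fails with probability at most $Ce^{-cj^2}$. The number of cells meeting $T$ is $O(e^{jd})$.
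\end{proof}

Call a cell \emph{admissible} if it lies in the interior of $T$ and each of its sides is shorter than the distance of that side from $0$. For points of an admissible cell, $y^0$ can be omitted in Assumption \ref{a1}(b). The maximal admissible cells cover $T$ except for a subset of finitely many hyperplanes $\{x_i=\text{const}\}$.

Fix an admissible cell $R$ of level $j_R$. For $J\subset R$, define
\[ \mu=\lambda|_R\circ v^{-1},\qquad \tau_J(s,r)=\lambda\{x\in J:|v(x)-v(s)|\le r\},\qquad \tau=\tau_R. \]
For $j\ge j_R$, let $\Gamma_j$ be the set of corners of the cells of level $j$ in $R$, and let $\F_j=\sigma\{v(x):x\in\Gamma_j\}$. Let $P_j$ be the orthogonal projection in $L^2(\P)$ onto the span of $\{v_1(x):x\in\Gamma_j\}$, with $P_j=0$ for $j<j_R$. The projections increase with $j$, and
\begin{equation}\label{approx}
\|(1-P_j)v_1(x)\|\le Ce^{-j}\qquad(x\in R,\ j\ge j_R).
\end{equation}
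Here and below, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\P)$. Finally, let $\Q$ be the product of $\P$ and the uniform distribution of a point $s\in R$. Let $\G_j$ be the $\sigma$-algebra generated by $\F_j$ and the cell of level $j$ containing $s$.

We end this section by comparing our hypotheses with those of \cite{Lee}, where $H_i=\alpha$ for all $i$. For each $s\in T$, Assumption 1.2 of that paper supplies fields $\tilde v(A,\cdot)$, independent for disjoint $A\subset\R_+$, such that
\begin{equation}\label{lee}
\|v(x)-v(y)-\tilde v([a,b),x)+\tilde v([a,b),y)\|\le C\big(a^{1-\alpha}|x-y|+u^{\gamma_1}b^{\gamma_1-\alpha}+u^{\gamma_2}|x-y|^\alpha\big)
\end{equation}
whenever $x,y\in T$ are within distance $u\le r_0$ of $s$ and $a_0\le a<b\le\infty$. Here $0\le\gamma_1<\alpha$ and $\gamma_2>0$.

\begin{lemma}\label{lem:lee}
If Assumption \ref{a1}(a) and \eqref{lee} hold with constants independent of $s$, then Assumption \ref{a2} holds.
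\end{lemma}

\begin{proof}
Let $u=|x-s|$ and $u'=|y-s|$. By the Cauchy--Schwarz inequality, we may assume that $u$ is small and $u'\le u$. Put $b=(uu')^{-1/2}$. Approximate $v(x)-v(s)$ using $[a_0,b)$, and $v(y)-v(s)$ using $[b,\infty)$. The two approximations are independent. By \eqref{lee}, their relative errors are at most
\[ C\big(u^{1-\alpha}+(u'/u)^{(\alpha-\gamma_1)/2}+u^{\gamma_2}\big)\quad\text{and}\quad C\big((u'/u)^{(1-\alpha)/2}+u^{\gamma_2}\big). \]
The correlation of the two increments is bounded by a constant times the sum of these errors.
\end{proof}

\section{Sojourn time estimates}

This section uses only Assumption \ref{a1}. Let $J=I^*$ for a cell $I\subset R$ of level $j$, or else let $J=R$ and $j=j_R$. Let $\ell$ be large, and let
\begin{equation}\label{range}
r=e^{-j-\ell},\qquad K=\sqrt\ell,\qquad 1\le n\le(\log\ell)^{1/4}.
\end{equation}
The symbol $o(1)$ refers to $\ell\to\infty$, uniformly in $j$, $J$ and $n$. Note that $(Cn)^{Cn}=\ell^{o(1)}$.

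\subsection{Upper bounds}
For a \emph{configuration} $\x=(x^0,\dots,x^n)\in J^{n+1}$, let $E(\x)$ be the event that $|v(x^k)-v(x^0)|\le r$ for all $k$. Then
\[ \int_J\tau_J(s,r)^n\,ds=\int_{J^{n+1}}{\bf 1}_{E(\x)}\,d\x. \]
For an ordering $y^0,\dots,y^n$ of the points of $\x$, put $D_k^2=\sum_i\min_{k'<k}|y_i^k-y_i^{k'}|^{2H_i}$. Define
\[ M(\x)=\min_{\text{orderings}}\ \prod_{k=1}^n(D_k\vee r)^{-d}. \]
Condition on $v(y^0),v(y^1),\dots$ in turn, and use sectorial LND to bound each conditional density. This gives
\begin{equation}\label{crude}
\P(E(\x))\le(Cr^d)^nM(\x),\quad\text{and}\quad\P(E(\x)\,|\,\F_j)\le(Cr^d)^nM(\x)\ \text{ if }J=I^*.
\end{equation}
The second bound holds because, in each coordinate, the distance from $I^*$ to $\Gamma_j$ is at least half the side of $I^*$.

Let $\t$ be a tree on $\{0,\dots,n\}$ rooted at $0$. For an edge $e=(a,b)$, where $a$ is the parent, write
\[ z_e=x^b-x^a,\qquad \Lambda_e=\Lambda(z_e),\qquad X_e=\frac{v_1(x^b)-v_1(x^a)}{[z_e]}. \]
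On $J^{n+1}$, consider the measure
\[ \Pi_\t(d\x)=\frac1{\ell^n\lambda(J)}\prod_e([z_e]\vee r)^{-d}\,d\x. \]
Let $\pi$ be the probability measure with density proportional to $([z]\vee r)^{-d}$ on $\{[z]\le\sqrt Ne^{-j}\}$. Its normalizing constant is comparable to $\ell$, and under $\pi$ the level $\Lambda$ has density at most $C/\ell$. We will often use the following observation.
\begin{itemize}
\item[($*$)] For any prescribed vertex $a$, the measure $\Pi_\t$ is at most $C^n$ times the law of the configuration in which $x^a$ is uniform in $J$ and the $z_e$ are independent of $x^a$ and of each other, with law $\pi$.
\end{itemize}
Call $\x$ \emph{separated} for $\t$ if the levels $\Lambda_e$ lie in $[j+3K,j+\ell-3K]$ and differ pairwise by at least $3K$. By ($*$), the other configurations have $\Pi_\t$-measure at most $\ell^{-1/2+o(1)}$.

Almost every configuration carries a canonical tree. Let $e_n=(a_n,b_n)$, with $a_n<b_n$, label the $\rho$-closest pair of points. Delete $x^{b_n}$ and repeat, obtaining $e_{n-1},\dots,e_1$. We call $\h=(e_1,\dots,e_n)$ the \emph{history} of $\x$. It is a tree rooted at $0$, and $[z_{e_1}]\ge\dots\ge[z_{e_n}]$. Conversely, if $\x$ is separated for a history $\h$ and the levels of $e_1,\dots,e_n$ increase, then $\x$ has history $\h$, by the triangle inequality. The number of histories is
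\begin{equation}\label{count}
\prod_{k=1}^n\binom{k+1}2=\frac{n!\,(n+1)!}{2^n}.
\end{equation}
Call $\mathcal B\subset J^{n+1}$ \emph{thin} if, for every $\h$, the elements of $\mathcal B$ with history $\h$ have $\Pi_\h$-measure at most $\ell^{-1/5}$.

\begin{lemma}\label{lem:M}
If $\mathcal B$ is thin, then $C^n\int_{\mathcal B}M\,d\x=o(1)\,\ell^n\lambda(J)$ for any fixed $C$. Moreover,
\[ \int_{J^{n+1}}M\,d\x\le n!\,(C\ell)^n\lambda(J). \]
\end{lemma}

\begin{proof}
Put $\eta=\exp(-\sqrt{\log\ell})$. Call $\x$ degenerate if two of its points $y,y'$ satisfy $|y_i-y_i'|^{H_i}<\eta\rho(y,y')$ for some $i$. In that case, use an ordering that starts with these two points, and integrate in reverse order. Since $D_k$ is the $\rho$-distance from $y^k$ to a set of at most $k^N$ points of $J$, the integral over $y^k$ is at most $Ck^N\ell$. The integral over $y^1$ is at most $C\eta\ell$, because the set $\{|z_i|^{H_i}<\eta[z]\}$ occupies a proportion at most $C\eta$ of every ball $\{[z]\le u\}$. Thus degenerate configurations contribute at most $C^nn^2(n!)^N\eta\,\ell^n\lambda(J)$. By \eqref{range}, this is $o(1)\ell^n\lambda(J)$, even after multiplication by $C^n$.

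For nondegenerate $\x$, use the ordering $x^0,x^{b_1},\dots,x^{b_n}$ given by its history. Then $D_k\ge\eta[z_{e_k}]$, so
\[ M(\x)\le\eta^{-dn}\prod_e([z_e]\vee r)^{-d}. \]
Both $\eta^{-dn}$ and \eqref{count} are $\ell^{o(1)}$, which proves the first assertion.

It remains to consider nondegenerate configurations that are separated for their history. For these, every earlier point $y\ne x^{a_k}$ satisfies
\[ |x_i^{b_k}-y_i|^{H_i}\ge\eta(e^{3K}-1)[z_{e_k}]\ge[z_{e_k}]\quad\text{for all }i. \]
Hence $D_k=[z_{e_k}]$. Since the lengths $[z_{e_k}]$ are ordered, each history contributes at most $(C\ell)^n\lambda(J)/n!$. Now use \eqref{count}.
\end{proof}

By \eqref{crude} and Lemma \ref{lem:M},
\begin{equation}\label{upper}
\int_J\E[\tau_J(s,r)^n]\,ds\le n!\,(C\ell r^d)^n\lambda(J),
\end{equation}
and for $J=I^*$ the same bound holds conditionally on $\F_j$.

\subsection{Conditional lower bounds}
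In the rest of this section, $J=I^*$. Define
\[ m(x)=\sqrt{32/c_1}\;\E[v(x)\,|\,\F_j],\qquad \psi(x,y)=\rho(x,y)^{-d}\exp\Big(-\frac{|m(x)-m(y)|^2}{4\rho(x,y)^2}\Big). \]
The first lemma takes the place of independence between scales.

\begin{lemma}\label{lem:dec}
For every tree $\t$, and all $\x$ outside a deterministic set of $\Pi_\t$-measure at most $\ell^{-1/5}$,
\[ \P(E(\x)\,|\,\F_j)\ge(cr^d)^n\prod_{(a,b)\in\t}\psi(x^a,x^b). \]
\end{lemma}

\begin{proof}
Put $\Delta_e=P_{\Lambda_e+K}-P_{\Lambda_e-K}$. We keep the separated configurations such that
\begin{enumerate}
\item[(i)] $|x_i^b-y_i|\ge|x_i^b-x_i^a|$ for every edge $e=(a,b)$, every $y\in\Gamma_{\Lambda_e-K}$ and every $i$;
\item[(ii)] $\|\Delta_eX_{e'}\|^2\le\ell^{-1/4}$ for all edges $e\ne e'$.
\end{enumerate}
To estimate what is discarded, apply ($*$). If $x^b$ is the prescribed vertex, then (i) fails at $e$, on separated configurations, with probability at most $Ce^{-K}$. For (ii), prescribe an endpoint of $e'$, so that $X_{e'}$ is a vector independent of $\Lambda_e$. The function $u\mapsto\|P_uX_{e'}\|^2$ is nondecreasing and bounded by $c_0^2$. Hence the average of $\|\Delta_eX_{e'}\|^2$ over $\Lambda_e$ is at most $CK/\ell$. By Markov's inequality, the total discarded measure is at most $\ell^{-1/4+o(1)}$.

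By (i) and sectorial LND, $\|(1-P_{\Lambda_e-K})X_e\|^2\ge c_1$. By \eqref{approx}, $\|(1-P_{\Lambda_e+K})X_e\|\le Ce^{-K}$. Thus $\|\Delta_eX_e\|^2\ge c_1/2$. Separation makes the projections $\Delta_e$ orthogonal to each other and to $P_j$. For a real vector $u=(u_e)$, (ii) therefore gives
\[ \Big\|(1-P_j)\sum_eu_eX_e\Big\|^2\ge\sum_e\Big\|\Delta_e\sum_{e'}u_{e'}X_{e'}\Big\|^2\ge\Big(\frac{c_1}4-n^2\ell^{-1/4}\Big)|u|^2\ge\frac{c_1}8|u|^2. \]
So the conditional covariance matrix of $(X_e)$ has smallest eigenvalue at least $c_1/8$. Its determinant is at most $c_0^{2n}$.

It follows that the conditional density of $(v(x^b)-v(x^a))_{(a,b)\in\t}$ is at least $c^n\prod\psi(x^a,x^b)$ wherever each increment has norm at most the corresponding $[z_e]$. In these coordinates, $E(\x)$ is a set of volume $(\omega_dr^d)^n$, on which each increment has norm at most $2r\le[z_e]$.
\end{proof}

Let $g_\delta$ be the centered Gaussian density on $\R^N$ with independent coordinates of standard deviations $\delta^{1/H_i}$. We measure the roughness of $m$ by
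\[ \mathscr R=\frac1{\ell\lambda(J)}\int_j^{j+2\ell}e^{2u}\int_J\int_J|m(x)-m(y)|^2g_{e^{-u}}(x-y)\,dx\,dy\,du. \]
This is the integral of $|m(x)-m(y)|^2/\rho(x,y)^2$ against a measure of mass at most $C$. Since $m$ is centered Gaussian with $\|m(x)-m(y)\|\le C\rho(x,y)$, Jensen's inequality gives $\E e^{c\mathscr R}\le2$. Hence
\begin{equation}\label{rough}
\P\{\mathscr R>t\}\le2e^{-ct}.
\end{equation}
For integers $h\ge1$, put
\[ W_h=[j+2^{-h}\ell,\ j+3\cdot2^{-h-1}\ell],\qquad \psi_h(x,y)=\psi(x,y){\bf 1}_{\{\Lambda(x-y)\in W_h\}}. \]
The next lemma is deterministic. The important point is that its bound is polynomial in $t$.

\begin{lemma}\label{lem:col}
There is a constant $A_1$ with the following property for large $\ell$. Let $2\le t\le(\log\ell)^3$, $2^h\le\log\ell$ and $\mathscr R\le t$. Then every Borel set $S\subset J$ with $\lambda(S)\ge2^{-h-1}\lambda(J)$ satisfies
\[ \int_S\int_S\psi_h(x,y)\,dx\,dy>(2^ht)^{-A_1}\ell\lambda(J). \]
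\end{lemma}

\begin{proof}
For $\xi\in\R^d\setminus\{0\}$, put $f_\xi(z)=\exp(-|\xi|^2[z]^2/2)$ and
\[ \Phi(\xi)=\int_S\int_Se^{i\xi\cdot(m(x)-m(y))}f_\xi(x-y)\,dx\,dy. \]
For $|\xi|=1$, the Fourier transform of $f_\xi$ is a constant times a product of symmetric stable densities of indices $2H_i<2$. It is therefore at least $c\prod_i(1+|\zeta_i|)^{-3}$. On the other hand, for $0<\eps\le1$ we have $\hat g_\eps(\zeta)\le C\eps^{-3d}\prod_i(1+|\zeta_i|)^{-3}$. By scaling,
\[ \hat f_\xi\ge c\,\eps^{3d}|\xi|^{-d}\,\hat g_{\eps/|\xi|}. \]
Plancherel's theorem and $\cos u\ge1-u^2/2$ now show that $\Phi\ge0$ and
\begin{equation}\label{Phi}
\Phi(\xi)\ge c\,\eps^{3d}|\xi|^{-d}\int_S\int_S\Big(1-\frac12|\xi|^2|m(x)-m(y)|^2\Big)g_{\eps/|\xi|}(x-y)\,dx\,dy.
\end{equation}
If $\delta\le e^{-j}$, divide $J$ into at most $C\lambda(J)\delta^{-d}$ boxes with sides at most $\delta^{1/H_i}$. For $x,y$ in the same box, $g_\delta(x-y)\ge c\delta^{-d}$. The Cauchy--Schwarz inequality then gives
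\[ \int_S\int_Sg_\delta(x-y)\,dx\,dy\ge c\lambda(S)^2/\lambda(J)\ge c2^{-2h}\lambda(J). \]

Write $W_h=[a,b]$. The weight $w(\xi)=\exp(-e^{-2b}|\xi|^2/2)-\exp(-e^{-2a}|\xi|^2/2)$ is nonnegative, and it is at least $1/2$ when $e^{a+1}\le|\xi|\le e^b$. Integrate \eqref{Phi} over this annulus, substituting $u=\log(|\xi|/\eps)$ in the negative term. Provided $\eps\ge e^{-\ell}$, we get
\[ \int w\Phi\,d\xi\ge c\,\eps^{3d}\big(c2^{-3h}-C\eps^2t\big)\ell\lambda(J). \]
Take $\eps^2$ to be a small constant times $2^{-3h}/t$. The right-hand side is then at least $(2^ht)^{-C}\ell\lambda(J)$.

Let $\mathsf p_u$ be the density of $N(0,uI_d)$, and abbreviate $\rho=\rho(x,y)$. Fourier inversion gives
\[ (2\pi)^{-d}\int w\Phi\,d\xi=\int_S\int_S\big(\mathsf p_{\rho^2+e^{-2b}}-\mathsf p_{\rho^2+e^{-2a}}\big)(m(x)-m(y))\,dx\,dy. \]
The integrand is at most $\psi_h(x,y)$ when $e^{-b}\le\rho\le e^{-a}$. It is at most $Ce^{bd}$ when $\rho<e^{-b}$, and at most $Ce^{-2a}\rho^{-d-2}$ when $\rho>e^{-a}$. The last two regions contribute at most $C\lambda(J)$, which is negligible because $2^ht\le(\log\ell)^4$.
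\end{proof}

\begin{proposition}\label{prop:lower}
There is a constant $A_0\ge1$ such that, for large $\ell$, $j\ge j_R$, $2\le t\le(\log\ell)^3$ and $1\le n\le(\log\ell)^{1/5}$,
\[ \Q\{\tau(s,r)\ge t^{-A_0}n\ell r^d\,|\,\G_j\}\ge t^{-A_0n} \]
outside a set of $\Q$-measure at most $2e^{-ct}$.
\end{proposition}

\begin{proof}
Decreasing $n$ by a factor of at most $2$, we may assume that $n=2^D-1$. Fix a cell $I$ of level $j$ and let $J=I^*$. By \eqref{rough}, it suffices to work on $\{\mathscr R\le t\}$.

Put $\beta_h=(2^ht)^{-A_1}$. Starting from $S_0=J$ and $F_0=1$, define for $1\le h\le D$
\[ S_h=\Big\{x\in S_{h-1}:\int_{S_{h-1}}\psi_h(x,y)\,dy\ge\beta_h\ell\Big\},\qquad F_h(x)=F_{h-1}(x)\int_J\psi_h(x,y)F_{h-1}(y)\,dy. \]
The set $S=S_{h-1}\setminus S_h$ satisfies $\int_S\int_S\psi_h\le\beta_h\ell\lambda(J)$. By Lemma \ref{lem:col}, its measure is less than $2^{-h-1}\lambda(J)$. Hence $\lambda(S_D)\ge\lambda(J)/2$. By induction, on $S_D$,
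\begin{equation}\label{FD}
F_D\ge\prod_{h=1}^D(\beta_h\ell)^{2^{D-h}}\ge(t^{-C}\ell)^n,
\end{equation}
where we used $\sum_h2^{D-h}=n$ and $\sum_hh2^{D-h}\le4n$.

Identify $\{0,\dots,n\}$ with the subsets of $\{1,\dots,D\}$, with $0=\varnothing$. Let $\t$ be the tree in which $b\ne\varnothing$ has parent $b\setminus\{\min b\}$, and give that edge the type $h(e)=\min b$. Then
\[ \int_JF_D\,dx=\int_{J^{n+1}}\prod_{e=(a,b)}\psi_{h(e)}(x^a,x^b)\,d\x. \]
The integrand is supported on the set $\mathcal T$ where $\Lambda_e\in W_{h(e)}$ for all $e$. The exceptional set of Lemma \ref{lem:dec} contributes at most $\ell^{n-1/5}\lambda(J)$ to this integral. Since $t^{Cn}=\ell^{o(1)}$, that lemma and \eqref{FD} give
\[ \int_{\mathcal T}\P(E(\x)\,|\,\F_j)\,d\x\ge(t^{-C}\ell r^d)^n\lambda(J). \]

The event $E(\x)$ is invariant under the $n!$ permutations of $x^1,\dots,x^n$. We claim that a configuration belongs to at most $2^n$ of the permuted copies of $\mathcal T$. Indeed, on $\mathcal T$, the level of $x^a-x^b$ is within $1$ of $W_h$, where $h=\max(a\triangle b)$, and the intervals $W_h$ are far apart. So a permutation that takes a point of $\mathcal T$ into $\mathcal T$ preserves the function $\max(a\triangle b)$. Such permutations are the automorphisms of a complete binary tree with $2^D$ leaves, and there are $2^n$ of them. Consequently,
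\[ \int_J\E[\tau_J(s,r)^n\,|\,\F_j]\,ds\ge n!\,(t^{-C}\ell r^d)^n\lambda(J). \]
Apply the Paley--Zygmund inequality to $\tau_J^n$, with $s$ uniform in $J$, using the conditional form of \eqref{upper} at order $2n$. It shows that $\tau_J(s,r)\ge t^{-C}n\ell r^d$ with conditional probability at least $t^{-Cn}$. Finally, $\tau\ge\tau_J$ and $\lambda(J)=2^{-N}\lambda(I)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{The lower bound}
It is enough to control the occupation measure along a sparse sequence of scales. We keep track of the constant for use in Section 5.

\begin{lemma}\label{lem:LB}
Let $\kappa>0$. Suppose that for all sufficiently large $\ell$ and $n$ with $n\le(\log\ell)^{1/4}$, there is a deterministic partition of $\R^d$ into cubes $U$ of diameter $e^{-j_R-\ell}$ and common volume $|U|$ such that
\begin{equation}\label{cubes}
\E\sum_U\mu(U)^{n+1}\le(n+1)!\,(\kappa\ell|U|/2)^n\lambda(R).
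\end{equation}
Then, a.s., $\Hm(v(A))\ge2^{d+1}(\omega_d\kappa)^{-1}\lambda(A)$ for all Borel sets $A\subset R$.
\end{lemma}

\begin{proof}
Fix $b>1$. Take $\ell_k=b^k$, $n_k=\lceil b\log k\rceil$ and $r_k=e^{-j_R-\ell_k}$. Call a cube of the $k$th partition heavy if $\mu(U)>\kappa n_k\ell_k|U|/2$. By \eqref{cubes}, the expected total mass of these cubes is at most
\[ (n_k+1)!\,n_k^{-n_k}\lambda(R)\le Cn_k^2k^{-b}\lambda(R), \]
which is summable. Let $F_{k_0}$ be the set of points that lie in no heavy cube with $k\ge k_0$. Almost surely, these sets increase to a set of full $\mu$-measure.

Let $B$ be a ball of small radius $\delta$, and let $k$ be the first index with $r_k\le\delta/\log(1/\delta)$. As $\delta\to0$, we have $\ell_k\le(b+o(1))\log(1/\delta)$ and $\log k\sim\log\log\log(1/\delta)$. Summing over the cubes that meet $B\cap F_{k_0}$, we obtain
\begin{equation}\label{mass}
\mu(B\cap F_{k_0})\le\tfrac12\kappa n_k\ell_k\,\omega_d(\delta+r_k)^d\le(b^2+o(1))\,\kappa\omega_d2^{-d-1}\phi(2\delta).
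\end{equation}
Summing over a fine cover of $v(A)$ gives $\lambda(A\cap v^{-1}(F_{k_0}))\le b^2\kappa\omega_d2^{-d-1}\Hm(v(A))$. Let $k_0\to\infty$, and then let $b\downarrow1$ along a sequence.
\end{proof}

For any partition into cubes of diameter $r$, we have $\sum_U\mu(U)^{n+1}\le\int_R\tau(s,r)^nds$. So \eqref{upper} gives \eqref{cubes} with $\kappa=C$. Hence, a.s.,
\begin{equation}\label{LB}
\Hm(v(A))\ge C_1\lambda(A)\quad\text{for all Borel sets }A\subset R.
\end{equation}

\subsection{The upper bound}
We first combine conditional estimates at successive scales.

\begin{lemma}\label{lem:trial}
Let $j_1$ be large. For $1\le k\le p$, let $\ell_k\ge\sqrt{j_k}$, $j_{k+1}=j_k+2\ell_k$, $r_k=e^{-j_k-\ell_k}$ and $u_k>0$. Suppose that, for each $k$, we have $\Q\{\tau(s,r_k)\ge u_k\,|\,\G_{j_k}\}\ge\beta>0$ outside a set of $\Q$-measure at most $q$. Then
\[ \Q\{\tau(s,(1+4/\ell_k)r_k)<u_k\text{ for all }k\le p\}\le2q+e^{-\beta p/4}+5e^{-j_1}/\beta. \]
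\end{lemma}

\begin{proof}
Let $\bar v_k(x)$ be the value of $v$ at the lower corner of the cell of level $j_{k+1}$ containing $x$. On $\Omega_{j_{k+1}}$ we have $|\bar v_k-v|\le r_k/\ell_k$. Let $A_k\in\G_{j_{k+1}}$ be the event that
\[ \lambda\{x\in R:|\bar v_k(x)-\bar v_k(s)|\le(1+2/\ell_k)r_k\}\ge u_k. \]
On $\Omega_{j_{k+1}}$, this event is implied by $\tau(s,r_k)\ge u_k$, and it implies $\tau(s,(1+4/\ell_k)r_k)\ge u_k$. By Lemma \ref{lem:mc} and Markov's inequality, $q_k:=\Q(A_k\,|\,\G_{j_k})\ge\beta/2$ outside a set of measure at most $q+2e^{-j_1}/\beta$. Another application of Markov's inequality shows that $\sum_kq_k\ge\beta p/4$ outside a set of twice this measure. Since $(1-q_k)e^{q_k}\le1$, successive conditioning gives
\[ \int\prod_k{\bf 1}_{A_k^c}e^{q_k}\,d\Q\le1. \]
The lemma follows, because $\sum_k\P(\Omega_{j_{k+1}}^c)\le e^{-j_1}$.
\end{proof}

\begin{proposition}\label{prop:UB}
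For every admissible cell $R$, we have $\|\Hm(v(R))\|\le C_2\lambda(R)$.
\end{proposition}

\begin{proof}
Let $p$ be large and put $i_*=\lceil(\log p)^2\rceil$. We apply Proposition \ref{prop:lower} and Lemma \ref{lem:trial} in stages $i=2,\dots,i_*+1$. At stage $i$ we specify a number $b_i$, and let $G_i$ be the set of $s\in R$ such that
\[ \tau(s,2r_k)\ge\phi(r_k)/b_i\quad\text{for one of the radii $r_k$ of that stage.} \]
Put $G_1=\varnothing$.

For $2\le i\le i_*$, use
\[ j_k=\ell_k=3^k\quad(ip<k\le(i+1)p),\qquad t=i,\qquad n=\Big\lfloor\frac{\log p}{2A_0\log i}\Big\rfloor. \]
Then $t^{-A_0n}\ge p^{-1/2}$ and $\phi(r_k)\le C\ell_kr_k^d\log p$. With $b_i=Ci^{A_0+1}$, we get
\begin{equation}\label{stage}
\Q\{s\notin G_i\}\le4e^{-ci}+e^{-\sqrt p/4}+5\sqrt p\,e^{-3^p}\le Ce^{-ci}.
\end{equation}
For the last stage, put $L=3^{(i_*+1)p+1}$, $t=(\log L)^2$, $n=1$ and $p'=\lceil t^{A_0+1}\rceil$. Use $p'$ scales, with $\ell_k=L/p'$ and $j_k=L+2(k-1)L/p'$. Now $\phi(r_k)\le C\ell_kr_k^dp't$ and $t\le p^4$. With $b_{i_*+1}=p^C$, we get
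\begin{equation}\label{last}
\Q\{s\notin G_{i_*+1}\}\le Ce^{-c(\log L)^2}.
\end{equation}

We now construct a cover. Let $\varrho_i$ be the smallest radius $r_k$ of stage $i$. The radii of stage $i+1$ are at most $\varrho_i/4$. Put $G_2'=G_2$. For $i>2$, let $G_i'$ consist of the $s\in G_i$ for which $v(s)$ is at distance more than $\varrho_{i-1}$ from $v(G_{i-1})$. Each $s\in G_i'$ gives a ball $B(v(s),2r_k)$ that misses $v(G_{i-1})$ and has $\mu$-measure at least $\phi(r_k)/b_i$. Choose a disjoint subfamily of these balls whose fivefold enlargements cover them all. The sixfold enlargements cover the $2\varrho_i$-neighbourhood of $v(G_i')$, and the sum of $\phi$ over their diameters is at most
\[ Cb_i\,\lambda(R\setminus G_{i-1}). \]
Since $2\varrho_i+\varrho_{i-1}\le2\varrho_{i-1}$, induction shows that the enlarged balls from stages $2,\dots,i$ cover the $2\varrho_i$-neighbourhood of $v(G_i)$.

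Almost surely, $\Omega_{4L}$ occurs for all large $p$. On this event, the image of a cell of level $4L$ has diameter at most $4Le^{-4L}\le\varrho_{i_*+1}$. If the cell meets $G_{i_*+1}$, its image is already covered. Cover the image of each remaining cell of $R$ by one ball of radius $4Le^{-4L}$. These balls contribute at most $CL^{d+2}\lambda(R\setminus G_{i_*+1})$. Therefore, a.s.,
\[ \Hm(v(R))\le C\liminf_{p\to\infty}\bigg[\sum_{i=2}^{i_*+1}b_i\lambda(R\setminus G_{i-1})+L^{d+2}\lambda(R\setminus G_{i_*+1})\bigg]. \]
We have $\|\lambda(R\setminus G_i)\|\le\lambda(R)\,\Q\{s\notin G_i\}^{1/2}$. By \eqref{stage} and \eqref{last}, the $L^2$-norm of the bracket is at most
\[ C\lambda(R)\bigg[\sum_{i\ge2}i^{A_0+1}e^{-ci}+p^Ce^{-c(\log p)^2}+L^{d+2}e^{-c(\log L)^2}\bigg]\le C\lambda(R). \]
Fatou's lemma completes the proof.
\end{proof}

\subsection{Absolute continuity and additivity}
Put $\nu(A)=\Hm(v(A))$. This is an outer measure on $T$. The part of a hyperplane $\{x_i=\text{const}\}$ in $T$ is covered by $O(e^{j(d-1)})$ cells of level $j$, so it is $\nu$-null by Lemma \ref{lem:mc}. Summing Proposition \ref{prop:UB} over nonoverlapping admissible cells, we obtain $\|\nu(J)\|\le C_2\lambda(J)$ for every interval $J\subset T$. In particular, $\nu(T)<\infty$ and $v(T)$ has Lebesgue measure zero, a.s.

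On an admissible cell $R$, let $f_j$ equal $\nu(I)/\lambda(I)$ on each cell $I$ of integer level $j$. For each sample path, subadditivity makes $(f_j)$ a nonnegative submartingale on $R$. Hence $\int_Rf_j^2$ increases with $j$. By Proposition \ref{prop:UB}, its expectation is bounded. So, a.s., $f_j$ converges in $L^2(R)$ to some $f$, and $\nu(I)\le\int_If$ for all cells $I\subset R$. It follows that, a.s., $\nu$ vanishes on all Lebesgue null subsets of $T$.

Next, fix $s\in T$ with nonzero coordinates, and let $T'=\{x\in T:|x_i-s_i|\ge\eps\}$. By sectorial LND, $v(s)$ has a conditional density given the restriction of $v$ to $T'$. Since $v(T')$ is Lebesgue null, $v(s)\notin v(T')$ a.s. Take all $i$ and all rational $\eps>0$, and apply Fubini's theorem. We find that the Borel set
\[ T_0=\{s\in T:v^{-1}(v(s))=\{s\}\} \]
has full measure a.s.

A continuous injection maps Borel sets to Borel sets. Hence $\nu(A)=\Hm(v(A\cap T_0))$ is a finite Borel measure, and it is absolutely continuous. Its density $\theta$ is at least $C_1$ by \eqref{LB}. This proves Theorem \ref{thm1}. \qed

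\section{Proof of Theorem \ref{thm2}}

We now impose Assumption \ref{a2} as well. Fix an admissible cell $R$ and numbers $V_\pm>0$ such that
\[ V_-u^d\le\lambda\{x\in T:\sigma(x,s)\le u\}\le V_+u^d \]
for all $s\in R$ and all sufficiently small $u$. Put $\kappa_\pm=d(2\pi)^{-d/2}V_\pm$. For $s\in R$ and $b\ge a$ large,
\begin{equation}\label{annulus}
\kappa_-(b-a)-C\le\int_{a\le\Lambda(z)\le b}\frac{dz}{(2\pi\sigma(s,s+z)^2)^{d/2}}\le\kappa_+(b-a)+C.
\end{equation}
To see this, replace the domain by $\{e^{-b}\le\sigma(s,s+z)\le e^{-a}\}$, at a bounded cost, and integrate by parts. We keep the notation of Section 3, except that $o(1)$ may now depend on $R$ and $V_\pm$.

\subsection{Sharp moments}
For fixed $s\in T$, put $X_z=(v_1(s+z)-v_1(s))/[z]$ if $s+z\in T$, and $X_z=0$ otherwise. Under $\pi$, the level is bounded below and has density at most $C/\ell$. So Assumption \ref{a2} gives
\[ \iint\langle X_z,X_{z'}\rangle^2\,\pi(dz)\pi(dz')\le C/\ell. \]
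The left-hand side is the squared Hilbert--Schmidt norm of the operator $\int X_z\otimes X_z\,\pi(dz)$. Hence $\int\langle X_z,Y\rangle^2\pi(dz)\le C\ell^{-1/2}\|Y\|^2$ for every $Y\in L^2(\P)$. In particular,
\begin{equation}\label{bessel}
\pi\{z:|\langle X_z,Y\rangle|>\ell^{-1/8}\}\le C\ell^{-1/4}\quad\text{if }\|Y\|\le c_0.
\end{equation}

Let $\mathcal S\subset J^{n+1}$ be the set of configurations that are separated for their history and satisfy $|\langle X_e,X_{e'}\rangle|\le\ell^{-1/8}$ for all distinct edges of that history. Put
\[ w(\x)=\prod_{(a,b)\in\h}(2\pi\sigma(x^a,x^b)^2)^{-d/2}, \]
where $\h$ is the history of $\x$.

\begin{lemma}\label{lem:sharp}
The complement of $\mathcal S$ is thin. For $\x\in\mathcal S$, the density of $(v(x^k)-v(x^0))_{k=1}^n$ equals $(1+o(1))w(\x)$ on $B(0,r)^n$. Moreover,
\begin{equation}\label{sharp}
c\,(n+1)!\Big(\frac{(\kappa_--o(1))\ell}2\Big)^n\le\frac1{\lambda(J)}\int_{\mathcal S}w\,d\x\le(n+1)!\Big(\frac{(\kappa_++o(1))\ell}2\Big)^n.
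\end{equation}
\end{lemma}

\begin{proof}
Given $e\ne e'$, apply ($*$) with the endpoint of $e$ that remains connected to $e'$ when $e$ is removed. Then $X_{e'}$ does not depend on $z_e$, and \eqref{bessel} applies. This proves that the complement of $\mathcal S$ is thin.

For $\x\in\mathcal S$, the correlation matrix of $(X_e)$ differs from the identity by $O(\ell^{-1/8})$ in each entry. The passage from $(v(x^k)-v(x^0))_k$ to the increments along the edges has unit Jacobian. On $B(0,r)^n$, the increment along $e$ has norm at most $2r\le2e^{-3K}[z_e]$. This gives the assertion about the density.

For \eqref{sharp}, fix a history and divide $[j+3K,j+\ell-3K]$ into bins of length $3K$, with possibly one incomplete bin. Assign a bin to each edge, and integrate over $z_{e_n},\dots,z_{e_1}$ in that order. By \eqref{annulus}, a complete bin contributes between $3K(\kappa_--o(1))$ and $3K(\kappa_++o(1))$.

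For the upper bound, sum over all nondecreasing sequences of bins. For the lower bound, take $x^0$ in the middle half of $J$, and use increasing sequences of nonadjacent complete bins. The resulting configurations lie in $J^{n+1}$, are separated, and have the prescribed history. In both cases the number of sequences is $((1+o(1))\ell/3K)^n/n!$. Multiply by \eqref{count}. In the lower bound, removing the complement of $\mathcal S$ costs at most $\ell^{n-1/5+o(1)}\lambda(J)$, which is negligible.
\end{proof}

\begin{lemma}\label{lem:rep}
Let $J=I^*$ and $Y=\int_{\mathcal S}\P(E(\x)\,|\,\F_j)\,d\x$. Then $\P\{Y\ge\frac12\E Y\}=1-o(1)$.
\end{lemma}

\begin{proof}
Let $v'$ be a conditionally independent copy of $v$ given $\F_j$, and let $E'(\x')$ be the event $E(\x')$ for $v'$. Then
\[ \E Y^2=\int_{\mathcal S}\int_{\mathcal S}\P(E(\x)\cap E'(\x'))\,d\x\,d\x'. \]
The pair $(v,v')$ is centered Gaussian, and $\E[v_1(x)v_1'(y)]=\langle P_jv_1(x),v_1(y)\rangle$. Fix $\x\in\mathcal S$. By ($*$) and \eqref{bessel}, all $\x'$ outside a thin set satisfy
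\[ |\langle P_jX_e(\x),X_{e'}(\x')\rangle|\le\ell^{-1/8} \]
for all edges $e,e'$ of the two histories. For such $\x'\in\mathcal S$, the density computation of Lemma \ref{lem:sharp}, applied to all $2n$ edges, gives
\[ \P(E(\x)\cap E'(\x'))=(1+o(1))\P(E(\x))\P(E(\x')). \]
By \eqref{crude} and Lemma \ref{lem:M}, the remaining pairs contribute at most $o(1)\,n!\,(C\ell r^d)^{2n}\lambda(J)^2$. Lemma \ref{lem:sharp} gives $\E Y\ge c\,n!\,(\kappa_-\ell\omega_dr^d/4)^n\lambda(J)$, so this contribution is $o((\E Y)^2)$. Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{The lower bound}
Take $J=R$. Partition $\R^d$ by a lattice of cubes $U$ of diameter $r$, translated uniformly at random. Let $\Psi(y^1,\dots,y^n)$ be the probability that $0,y^1,\dots,y^n$ lie in one cube. Then $0\le\Psi\le1$, the function $\Psi$ vanishes outside $B(0,r)^n$, and $\int\Psi=|U|^n$. The average of $\E\sum_U\mu(U)^{n+1}$ over the translations equals
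\[ \int_{R^{n+1}}\E\,\Psi\big(v(x^1)-v(x^0),\dots,v(x^n)-v(x^0)\big)\,d\x\le(1+o(1))|U|^n\int_{\mathcal S}w\,d\x+o(1)(\ell r^d)^n\lambda(R), \]
by \eqref{crude} and Lemmas \ref{lem:M} and \ref{lem:sharp}. Some deterministic translation does at least as well as the average. Hence \eqref{cubes} holds for every $\kappa>\kappa_+$, and Lemma \ref{lem:LB} gives
\begin{equation}\label{sharpLB}
\nu(R)\ge\frac{2^{d+1}}{\omega_d\kappa_+}\lambda(R)\quad\text{a.s.}
\end{equation}

\subsection{The upper bound}
Fix $0<\kappa'<\kappa_-$, $\kappa''>\kappa_+$ and $0<\delta<1$. Put
\[ \varrho=\frac{\kappa'}{\kappa''},\qquad\Theta=\frac{1+\delta}\delta\log\frac{1+\delta}\varrho. \]
Let $J=I^*$ and $Z=2\tau_J(s,r)/(\omega_dr^d\ell)$. Write $\P_*$ and $\E_*$ for probability and expectation given $\F_j$, with $s$ uniform in $J$. Let $n,\ell\to\infty$ with $2n\le(\log\ell)^{1/4}$, and put $n'=\lceil\delta n\rceil$. With probability $1-o(1)$,
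\begin{equation}\label{three}
\E_*Z^n\ge2\,n!\,(\kappa')^n,\qquad\E_*Z^{n\pm n'}\le(n\pm n')!\,(\kappa'')^{n\pm n'}.
\end{equation}
The first bound follows from Lemmas \ref{lem:sharp} and \ref{lem:rep}. For the other two, \eqref{crude} and Lemmas \ref{lem:M} and \ref{lem:sharp} give $\E\E_*Z^k\le(k+1)!(\kappa_++o(1))^k+C^k$, and we apply Markov's inequality.

Put $u=\kappa''\varrho^{1/\delta}(n-n')$. When \eqref{three} holds,
\[ \E_*[Z^n;Z\le u]\le u^{n'}\E_*Z^{n-n'}\le n!\,(\kappa')^n. \]
Hence $\E_*[Z^n;Z>u]\ge n!\,(\kappa')^n$. Apply H\"older's inequality with the moment of order $n+n'$. Since $(k!)^{1/k}/k$ decreases in $k$, we get
\begin{equation}\label{tail}
\P_*\{Z>u\}\ge\Big(\frac{\varrho n}{n+n'}\Big)^{n(n+n')/n'}=e^{-(\Theta+o(1))n}.
\end{equation}

Fix $b>1$. Apply Lemma \ref{lem:trial} to the $p$ scales
\[ j_k=b^k,\qquad\ell_k=\tfrac12(b-1)b^k\qquad(p<k\le2p), \]
with $n=\lfloor(1-\delta)\Theta^{-1}\log p\rfloor$ and $u_k=\frac12u\,\omega_dr_k^d\ell_k$. By \eqref{tail}, for large $p$ we may take $\beta=p^{-1+\delta/2}$ and $q=o(1)$. So the probability that all $p$ scales fail tends to zero. Also,
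\[ \frac{\ell_k}{\log(1/r_k)}=\frac{b-1}{b+1},\qquad\log\log\log(1/r_k)\sim\log p. \]
Letting $p\to\infty$ and then $b\to\infty$, we conclude that, $\Q$-a.e.,
\begin{equation}\label{density}
\limsup_{r\to0}\frac{\mu(B(v(s),r))}{\phi(2r)}\ge D:=\frac{\omega_d\kappa''}{2^{d+1}}\cdot\frac{(1-\delta)^2\varrho^{1/\delta}}\Theta.
\end{equation}

Let $A$ be the set of $s\in R$ where \eqref{density} holds. By Theorem \ref{thm1}, $\nu(R\setminus A)=0$, and the restriction of $\Hm$ to $v(R)$ is a finite measure. For $D'<D$, the Vitali theorem for this measure gives disjoint balls $B_k$, of uniformly small radii, that cover $\Hm$-almost all of $v(A)$ and satisfy $\mu(B_k)\ge D'\phi(\operatorname{diam}B_k)$. Their total $\mu$-measure is at most $\lambda(R)$. Hence
\begin{equation}\label{sharpUB}
\nu(R)\le\lambda(R)/D\quad\text{a.s.}
\end{equation}

By Assumption \ref{a1}(a), $V_\pm$ can be chosen independently of $R$. With $\delta=1/2$, \eqref{sharpUB} then bounds $\theta$ by a constant. This proves (a).

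For (b), recall that, for a.e.\ $s$, $\theta(s)$ is the limit of $\nu(R)/\lambda(R)$ as the cell $R$ shrinks to $s$. Along such cells, we may take $\kappa',\kappa_-,\kappa_+,\kappa''$ all converging to $\kappa(s)=d(2\pi)^{-d/2}V(s)$. Then $\varrho\to1$. Let $\delta\to0$ afterwards, so that $\Theta\to1$. By \eqref{sharpLB} and \eqref{sharpUB}, a.s., for a.e.\ $s$,
\[ \theta(s)=\frac{2^{d+1}}{\omega_d\kappa(s)}=\frac{2^{3d/2}\Gamma(d/2)}{V(s)}. \]
This proves (b). \qed

\section{Examples}

\subsection{Fractional Brownian motion}
Let $\sigma(x,y)=|x-y|^\alpha$ and $v(0)=0$. Strong LND \cite{P78} implies Assumption \ref{a1} on every compact interval. For $|z'|\le|z|$, the covariance of the increments at $s$ with displacements $z$ and $z'$ satisfies
\begin{equation}\label{fbm}
\tfrac12\big||z|^{2\alpha}+|z'|^{2\alpha}-|z-z'|^{2\alpha}\big|\le C|z|^\alpha|z'|^\alpha(|z'|/|z|)^{\alpha\wedge(1-\alpha)}.
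\end{equation}
So Assumption \ref{a2} holds. When $N=\alpha d$, the function $V$ is the constant $\omega_N$. Theorem \ref{thm2} shows that the measure function in Talagrand's upper bound is exact, and gives the following value.

\begin{theorem}
Let $v$ be a fractional Brownian motion of index $\alpha$ from $\R^N$ to $\R^d$, with $N=\alpha d$. Then, a.s., for all Borel sets $A\subset\R^N$,
\[ \Hm(v(A))=\frac{2^{3d/2}\Gamma(d/2)}{\omega_N}\,\lambda(A). \]
\end{theorem}

For planar Brownian motion, the constant is $4$.

\subsection{Brownian sheet and fractional Brownian sheets}
Let $v_1$ have covariance
\[ \prod_{i=1}^N\tfrac12\big(x_i^{2H_i}+y_i^{2H_i}-|x_i-y_i|^{2H_i}\big). \]
Assumption \ref{a1} holds on every compact interval $T\subset(0,\infty)^N$ \cite{AX05,WX07}.

For the purpose of computing covariances, identify $v_1(x)$ with $\bigotimes_i\beta_i(x_i)$, where $\beta_i$ is a one-parameter fractional Brownian motion of index $H_i$. Put $\delta_i(u)=\beta_i(s_i+u)-\beta_i(s_i)$. Uniformly on $T$,
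\[ v_1(s+z)-v_1(s)=\sum_i\delta_i(z_i)\otimes\bigotimes_{k\ne i}\beta_k(s_k)+O([z]^2)\quad\text{in }L^2. \]
Let $\gamma=\min_i\min\{1,H_i^{-1}-1\}$. Then $|\langle\delta_i(u),\beta_i(s_i)\rangle|\le C|u|^{H_i(1+\gamma)}$. Therefore, for $[z']\le[z]$,
\[ \langle v_1(s+z)-v_1(s),v_1(s+z')-v_1(s)\rangle=\sum_i\langle\delta_i(z_i),\delta_i(z_i')\rangle\prod_{k\ne i}s_k^{2H_k}+O([z]^{1+\gamma}[z']). \]
By \eqref{fbm}, $|\langle\delta_i(u),\delta_i(u')\rangle|\le C|u|^{H_i(1-\gamma)}|u'|^{H_i(1+\gamma)}$. This verifies Assumption \ref{a2}. Taking $z'=z$ and using Dirichlet's volume formula, we find
\[ V(s)=\frac{2^N\prod_i\Gamma(1+\frac1{2H_i})}{\Gamma(1+\frac d2)}\prod_is_i^{1-H_id}. \]
Since $v$ vanishes on the boundary of $\R_+^N$, monotone convergence gives the following theorem.

\begin{theorem}
Let $v$ be a fractional Brownian sheet in $\R^d$ with $\sum_i1/H_i=d$. Then, a.s., for all Borel sets $A\subset\R_+^N$,
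\[ \Hm(v(A))=\frac{2^{3d/2-N}\,\Gamma(\frac d2)\,\Gamma(1+\frac d2)}{\prod_i\Gamma(1+\frac1{2H_i})}\int_A\prod_is_i^{H_id-1}\,ds. \]
For the Brownian sheet in $\R^{2N}$, the right-hand side is $4^NN!\,(N-1)!\int_A(s_1\cdots s_N)^{N-1}ds$.
\end{theorem}

\subsection{Systems of stochastic wave equations}
Let $U(t,x)\in\R^d$ solve $\partial_t^2U=\partial_x^2U+\dot W$ on $\R_+\times\R$ with zero initial data. The components of $\dot W$ are independent and white in time. In space they are either white (put $\beta=1$) or have covariance $|x-y|^{-\beta}$ with $0<\beta<1$.

In the coordinates $(t\pm x)/\sqrt2$, Assumption \ref{a1} holds with $H_1=H_2=1-\beta/2$ on sufficiently small compact rectangles $T\subset\{t>0\}$; see \cite{LX19} and \cite[Section 7.2]{Lee}. Theorem \ref{thm1} therefore applies on such rectangles when $d(2-\beta)=4$.

For white noise, $U(t,x)=\frac12W(\Delta(t,x))$, where $\Delta(t,x)$ is the backward light cone. The covariance of two increments is then bounded in absolute value by the smaller of their variances, which gives Assumption \ref{a2}. Also,
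\[ \sigma((t,x),(t+u,x+y))^2=\tfrac t4(|u+y|+|u-y|)+O(u^2+y^2), \]
so that $V(t,x)=16/t^2$ when $d=4$.

\begin{theorem}
For space-time white noise, $d=4$ and $T$ as above, a.s.,
\[ \Hm(U(A))=4\int_At^2\,dt\,dx\quad\text{for all Borel sets }A\subset T. \]
\end{theorem}

\subsection{A field with random density}\label{ex:random}
We show that Theorem \ref{thm2}(a) fails under Assumption \ref{a1} alone. Let $f:[1,2]\to[0,1]^2$ be Hilbert's curve, which is $\frac12$-H\"older and measure preserving. Let $B$ be planar Brownian motion, and let $\Xi$ be an independent $2\times2$ matrix of independent standard normal variables. Then $v=B+\Xi f$ satisfies Assumption \ref{a1} on $T=[1,2]$, with $H_1=\frac12$ and $d=2$.

Condition on $\Xi$. The occupation measure of $\Xi f$ has density at most $|\det\Xi|^{-1}$. Since $\mathsf p_u\le2\mathsf p_{2\delta}$ for $\delta\le u\le2\delta$, we have
\[ \int_\delta^{2\delta}\mathsf p_u(y-\Xi f(t+u)){\bf 1}_T(t+u)\,du\le\frac2{|\det\Xi|}\qquad(t\in T,\ y\in\R^2). \]
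Sum this over dyadic $\delta$ between $r^2$ and $1$, and apply the Markov property of $B$ at ordered times. For cubes $U$ of diameter $r=e^{-j_R-\ell}$ and large $\ell$, this gives
\[ \E\Big[\sum_U\mu(U)^{n+1}\,\Big|\,\Xi\Big]\le(n+1)!\,\Big(r^2+\frac{C\ell|U|}{|\det\Xi|}\Big)^n\lambda(R). \]
The proof of Lemma \ref{lem:LB} uses only \eqref{cubes}, so it applies conditionally with $\kappa=C/|\det\Xi|$. Hence $\Hm(v(T))\ge c\,|\det\Xi|$ a.s., and the right-hand side is an unbounded random variable.

\end{document}
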